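\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tN}{\widetilde{N}}
\DeclareMathOperator{\vb}{vb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[A soluble group with infinite virtual first Betti number]{A finitely presented soluble group with infinite virtual first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

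\begin{abstract}
We construct a finitely presented, torsion-free, residually finite soluble group of derived length $4$ whose subgroups of finite index have unbounded first Betti number. This disproves a conjecture of Bridson and Kochloukova. It also shows that a finitely presented group with infinite virtual first Betti number need not be large, even if it is hyperbolic. More generally, for every finitely presented soluble group $H$ we construct a finitely presented soluble group that virtually maps onto every finite direct power of $H$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{virtual Betti numbers} of a group $G$ are
\[
\vb_j(G)=\sup\{\dim_\Q H_j(G_0,\Q) : G_0\le G \text{ of finite index}\}.
\]
A group is \emph{large} if a subgroup of finite index maps onto a non-abelian free group. Large groups have $\vb_1=\infty$. The converse fails for finitely generated groups, as $\Z\wr\Z$ shows. Whether it holds for finitely presented groups is a question recorded by Button \cite{But} and by Bridson and Kochloukova \cite{BK}. The latter authors point out that a finitely presented amenable group with $\vb_1=\infty$ would settle it.

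The known results for soluble groups all give finiteness. Bridson and Kochloukova proved that $\vb_1(G)<\infty$ if $G$ is finitely presented and nilpotent-by-abelian-by-finite; they report that Jaikin-Zapirain obtained the metabelian case independently. They deduced the same conclusion for abelian-by-polycyclic groups of type $\mathrm{FP}_3$ and for soluble groups of type $\mathrm{FP}_\infty$. Under stronger hypotheses, Kochloukova and Mokari \cite{KM} and Mirzaii and Mokari \cite{MM} proved finiteness of higher virtual Betti numbers for abelian-by-polycyclic and nilpotent-by-abelian groups. The general case was conjectured in \cite{BK}.

\medskip
\noindent\textbf{Conjecture} (Bridson--Kochloukova). \emph{If $G$ is finitely presented and soluble, then $\vb_1(G)$ is finite.}
\medskip

To our knowledge both the conjecture and the largeness question have remained open. We settle both in the negative.

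\begin{mainthm}\label{A}
There is a finitely presented, torsion-free, residually finite soluble group $G$ of derived length $4$ with the following property: for every $r>8$, some subgroup of index less than $36^r$ in $G$ retracts onto $\Z^{3r}$. In particular $\vb_j(G)=\infty$ for every $j\ge1$.
\end{mainthm}

\begin{maincor}\label{B}
There is a torsion-free word-hyperbolic group that has infinite virtual first Betti number and is not large.
\end{maincor}

The construction is not restricted to abelian virtual quotients.

\begin{mainthm}\label{C}
For every finitely presented group $H$ there is a finitely presented group $G$ such that, for every $n$, some subgroup of finite index in $G$ maps onto the direct power $H^n$. If $H$ is soluble, or amenable, or has no non-abelian free subgroup, then $G$ has the same property. If $H$ is polycyclic, then $G$ is residually finite.
\end{mainthm}

This has a consequence for the structure of finitely presented soluble groups. Robinson and Strebel \cite{RS} found examples that are not virtually nilpotent-by-abelian; see also \cite{GS}. These examples are abelian-by-nilpotent, and every finitely presented abelian-by-polycyclic group is virtually nilpotent-by-nilpotent (see Brookes \cite{Bro}). We know of no earlier finitely presented soluble group that is not virtually nilpotent-by-nilpotent. Recall that the \emph{Fitting length} of a soluble group is the least length of a normal series with nilpotent factors.

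\begin{maincor}\label{D}
For every $k$ there is a finitely presented, residually finite soluble group in which every subgroup of finite index has Fitting length at least $k$.
\end{maincor}

The conjecture is thus true in derived length at most $2$ and false in derived length $4$. We do not decide the case of derived length $3$, nor whether it holds for groups of type $\mathrm{FP}_n$ for some finite $n\ge3$.

\subsection*{The idea}
Let $\Z^4$ act on a Cantor set $X$ with infinitely many finite orbits, and let $C(X,\Delta)$ be the group of locally constant functions from $X$ to a group $\Delta$. Then $C(X,\Delta)\rtimes\Z^4$ virtually maps onto every finite power of $\Delta$. However, if $\Delta\neq1$ is soluble, this group is not even finitely generated, because each finite orbit contributes a homomorphism onto $\Delta^{\mathrm{ab}}$.

We take $X$ to be a compact vector space over $\F_3$ and choose an automorphism $\sigma$ of $\Delta$ with $\sigma^3=1$ and $[\Delta,\sigma]=\Delta$. For each polynomial $p$ of degree at most two on $X$, we adjoin the automorphism of $C(X,\Delta)$ that acts by $\sigma^{p(y)}$ at the point $y$. Under a condition on $H_2(\Delta)$, all relations among functions and polynomials then follow from those involving at most four coordinates of $X$ (Section~\ref{s:local}). For a suitable action of $\Z^4$, these in turn follow from finitely many relations (Section~\ref{s:fp}).

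The action of $\Z^4$ is a version of the device of Baumslag \cite{Bau} and Remeslennikov \cite{Rem}, which underlies the notion of tameness of Bieri and Strebel \cite{BS}. The centrality argument in Section~\ref{s:local} is of a kind familiar from Steinberg groups. Relations between copies of a perfect group supported on clopen sets are also propagated, by a different method, in the construction of a finitely presented simple amenable group \cite{OAI}. In our setting the quadratic polynomials make up for the lack of perfectness.

\subsection*{Conventions}
We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$, and $G'$ is the derived subgroup of $G$. Homology is integral unless stated otherwise. For a central extension $1\to Z\to E\to\Gamma\to1$ we use the natural exact sequence of Ganea \cite{Gan},
\begin{equation}\label{ganea}
Z\otimes E^{\mathrm{ab}}\to H_2(E)\to H_2(\Gamma)\to Z\to E^{\mathrm{ab}}\to\Gamma^{\mathrm{ab}}\to0 .
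\end{equation}
Here the map $H_2(\Gamma)\to Z$ is the image of the extension class under the universal coefficient epimorphism $H^2(\Gamma,Z)\to\Hom(H_2(\Gamma),Z)$, whose kernel is $\Ext(\Gamma^{\mathrm{ab}},Z)$.

\section{The construction}\label{s:constr}

\subsection{Admissible pairs}
For an automorphism $\sigma$ of a group $\Delta$, let $[\Delta,\sigma]$ be the subgroup generated by the elements $\delta^{-1}\sigma(\delta)$. It is normal and $\sigma$-invariant. Put $H_2(\Delta)_\sigma=H_2(\Delta)/(\sigma-1)H_2(\Delta)$.

\begin{definition}
The pair $(\Delta,\sigma)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\Delta$ is finitely presented and $\sigma^3=1$;
\item[(A2)] $[\Delta,\sigma]=\Delta$;
\item[(A3)] $H_2(\Delta)_\sigma=0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{hom}
Assume \textup{(A1)} and \textup{(A2)}. Then $\Delta^{\mathrm{ab}}$ is finite of order prime to $3$. If $K=\Delta\rtimes T$, where $T$ is $\Z$ or $\Z/3$ and a generator of $T$ acts as $\sigma$, then $K'=\Delta$ and $H_2(K)\cong H_2(\Delta)_\sigma$.
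\end{lemma}

\begin{proof}
The map $\sigma-1$ is surjective on $\Delta^{\mathrm{ab}}$ and nilpotent on $\Delta^{\mathrm{ab}}\otimes\F_3$. So $\Delta^{\mathrm{ab}}\otimes\F_3=0$, which gives the first claim. The equality $K'=\Delta$ follows from (A2).

As $\Delta^{\mathrm{ab}}$ is finite, $\sigma-1$ is bijective on it, so $H_i(T,\Delta^{\mathrm{ab}})=0$ for all $i$. Also $H_2(T)=0$. In the Lyndon--Hochschild--Serre spectral sequence of a split extension, the differentials leaving the bottom row vanish. Hence $H_2(K)\cong H_0(T,H_2(\Delta))$.
\end{proof}

\begin{example}[The Hantzsche--Wendt group]\label{HW}
Let $\Delta$ be the group of isometries of $\mathbb{R}^3$ generated by
\begin{align*}
\alpha(x_1,x_2,x_3)&=(x_1+\tfrac12,\,-x_2+\tfrac12,\,-x_3),\\
\beta(x_1,x_2,x_3)&=(-x_1,\,x_2+\tfrac12,\,-x_3+\tfrac12),\\
\gamma(x_1,x_2,x_3)&=(-x_1+\tfrac12,\,-x_2,\,x_3+\tfrac12).
\end{align*}
The squares of these maps generate the normal subgroup $\Z^3$ of integer translations, and $\alpha\beta\gamma=1$. So $\Delta/\Z^3$ is a Klein four-group, and $\Delta$ is metabelian and polycyclic. Every element outside $\Z^3$ shifts some coordinate by an element of $\frac12+\Z$, so the action is free. Thus $\Delta$ is torsion-free and $\mathbb{R}^3/\Delta$ is a closed orientable aspherical $3$-manifold.

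Cyclic permutation of the coordinates induces an automorphism $\sigma$ of order $3$ that permutes $\alpha,\beta,\gamma$ cyclically. In $\Delta/[\Delta,\sigma]$ the three generators coincide, and the relations $\alpha\beta\gamma=1$ and $(\alpha^2)^\beta=\alpha^{-2}$ give $\alpha^3=\alpha^4=1$. This proves (A2). By Lemma~\ref{hom} and Poincar\'e duality, $H_2(\Delta)\cong H^1(\Delta,\Z)=0$. So $(\Delta,\sigma)$ is admissible.
\end{example}

From now until Section~\ref{s:general}, $(\Delta,\sigma)$ denotes an admissible pair.

\subsection{A functor}
For a free abelian group $V$, put
\[
X(V)=\Hom(V,\F_3),\qquad P(V)=\Z\oplus V\oplus\Sym^2V .
\]
The space $X(V)$ is compact in the topology of pointwise convergence. The additive group $P(V)$ consists of the integer polynomials of degree at most $2$ in a basis of $V$. Each $p\in P(V)$ has a value $p(y)\in\F_3$ at each $y\in X(V)$. We write $P(V)$ multiplicatively as $\{t^p:p\in P(V)\}$, with $t=t^1$.

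Let $C(V)$ be the group of locally constant functions $X(V)\to\Delta$ under pointwise multiplication. Define
\[
N(V)=C(V)\rtimes P(V),\qquad (t^{-p}\phi\, t^{p})(y)=\sigma^{p(y)}(\phi(y)).
\]
For a clopen set $U\subseteq X(V)$ and $\delta\in\Delta$, let $\delta_U\in C(V)$ be the function equal to $\delta$ on $U$ and to $1$ elsewhere. These functions form a subgroup $\Delta_U$. We identify $\Delta$ with the constant functions.

A homomorphism $\lambda\colon V\to W$ induces a homomorphism $N(V)\to N(W)$, which sends $t^p$ to $t^{\lambda(p)}$ and $\phi$ to the function $y\mapsto\phi(y\circ\lambda)$. This makes $N$ a functor. In particular, if $V$ is a direct summand of $W$, we may regard $N(V)$ as a subgroup of $N(W)$. If $V$ has finite rank, then $N(V)$ is finitely presented, because $C(V)$ is a finite power of $\Delta$ and $P(V)$ is free abelian of finite rank.

\subsection{A module}
Define $g_1=x$ and $g_{i+1}=1+g_1\cdots g_i$ in $\Z[x]$. The polynomials $g_1,\dots,g_5$ are monic of degrees $1,1,2,4,8$. Put $f_i=g_i^{8/\deg g_i}$. Then $f_1,\dots,f_5$ are monic of degree $8$, and any two of them generate the unit ideal of $\Z[x]$.

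Let $\eps_1,\dots,\eps_5$ be the standard basis of $\Z^5$. For $d\in\Z^5$ write $|d|=\sum d_i$ and $f^d=\prod f_i^{d_i}$; the $d_i$ may be negative. For $|d|\ge0$ put
\[
V_d=\{g/f^d: g\in\Z[x],\ \deg g<8|d|\}\subset\Q(x).
\]
This is a free abelian group of rank $8|d|$. For $|d|\ge1$ there are exact sequences
\begin{equation}\label{residue}
0\to V_{d-\eps_i}\to V_d\to\Z[x]/(f_i)\to0,
\end{equation}
where the first map is inclusion and the second sends $g/f^d$ to $g\bmod f_i$. Since $\Z[x]/(f_i)\cong\Z^8$, the directed union
\[
R=\bigcup_d V_d
\]
is a free abelian group, and each $V_d$ is a direct summand of it.

Let $Q=\{f^{-e}:e\in\Z^5,\ |e|=0\}\le\Q(x)^\times$. This group is free abelian with basis $q_i=f_5/f_i$, $1\le i\le4$. Multiplication by $q=f^{-e}$ maps $V_d$ onto $V_{d+e}$, and we write $qd=d+e$. So $Q$ acts on $R$, and it acts simply transitively on $\{d:|d|=m\}$ for each $m$. By functoriality $Q$ acts on $N(R)$, and we define
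\[
G(\Delta,\sigma)=N(R)\rtimes Q=\bigl(C(R)\rtimes P(R)\bigr)\rtimes\Z^4,
\qquad qnq^{-1}=q\cdot n .
\]

\begin{theorem}\label{fp}
For every admissible pair, $G(\Delta,\sigma)$ is finitely presented.
\end{theorem}

The proof occupies the next two sections.

\section{Four variables suffice}\label{s:local}

For a finite set $S$, let $\Z S$ be the free abelian group on $S$, and write $N_S$, $C_S$, $P_S$ for $N(\Z S)$, $C(\Z S)$, $P(\Z S)$. We identify $X(\Z S)$ with $\F_3^S$ and write $y_b$ for the coordinates of a point $y$. Let $\Lambda_S=\Z\oplus\Z S\le P_S$ be the group of polynomials of degree at most one. We represent the elements of $\F_3$ by the integers $-1,0,1$.

\begin{proposition}\label{local}
Let $B$ be a finite set. Then $N_B$ is the colimit of its subgroups $N_S$ with $S\subseteq B$ and $|S|\le4$. That is, these subgroups generate $N_B$, and every family of homomorphisms from them to a group $\Gamma$ that is compatible with the inclusions $N_{S'}\le N_S$, $S'\subseteq S$, extends to $N_B$.
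\end{proposition}

We need one lemma.

\begin{lemma}\label{gen}
Let $S$ be finite and $U\subseteq\F_3^S$. The conjugates of $\Delta_U$ by the elements $t^\ell$, $\ell\in\Lambda_S$, generate the group of all functions in $C_S$ supported in $U$.
\end{lemma}

\begin{proof}
Let $E$ be the group they generate. Its elements are supported in $U$, and it is normalised by each $t^\ell$. Fix $y\in U$, and suppose that $E_1\le E$ maps onto $\Delta$ under evaluation at $y$. Given $z\ne y$, choose $\ell\in\Lambda_S$ with $\ell(y)=1$ and $\ell(z)=0$, and put
\[
E_2=\langle[\phi,t^\ell]:\phi\in E_1\rangle\le E .
\]
By (A2), evaluation at $y$ maps $E_2$ onto $\Delta$. Moreover $E_2$ is trivial at $z$ and at every point where $E_1$ is trivial. Starting with $\Delta_U$ and treating each $z\ne y$ in turn, we get $\Delta_{\{y\}}\le E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
There is nothing to prove if $|B|\le4$, so let $|B|\ge5$. Let $\tN$ be the colimit of the groups $N_S$ over all proper subsets $S\subsetneq B$. By induction on $|B|$, it suffices to show that the natural map $\pi\colon\tN\to N_B$ is an isomorphism.

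Each $N_S$ with $S\subsetneq B$ embeds in $\tN$, since it embeds in $N_B$. We work in $\tN$, where we may use any relation that holds in one of these subgroups. In particular, we may use any relation involving at most four elements of $B$.

\smallskip
\emph{Step 1: the polynomials.}
Each monomial $\mu\in P_B$ involves at most two variables, so it gives an element $t^\mu\in\tN$. Any two of these elements lie in a common $N_S$ with $|S|\le4$, so they commute. We obtain a homomorphism $P_B\to\tN$, $p\mapsto t^p$, extending those already given on the subgroups $P_S$.

\smallskip
\emph{Step 2: subgroups attached to hyperplanes.}
For $b\in B$ and $a\in\F_3$, let $\Delta_{b,a}\le N_{\{b\}}$ be the group $\Delta_U$ for $U=\{y_b=a\}$. Put
\[
M_{b,a}=\bigl\langle \Delta_{b,a}^{\,t^\ell}:\ell\in\Lambda_B\bigr\rangle,\qquad
M=\bigl\langle \Delta^{t^\ell}:\ell\in\Lambda_B\bigr\rangle .
\]
Applying Lemma~\ref{gen} in $N_S$, we see that $M$ contains $C_S$ for every $S\subsetneq B$, and that
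\begin{equation}\label{support}
\text{if } b\in S\subsetneq B \text{ and } \phi\in C_S \text{ is supported in } \{y_b=a\},\text{ then }\phi\in M_{b,a}.
\end{equation}
For each $b$ the three groups $M_{b,a}$ generate $M$, because each $\Delta_{b,a}$ lies in $M$ and $\Delta$ lies in the product of the $\Delta_{b,a}$.

If $\mu$ is a monomial, the conjugates of $\Delta_{b,a}$ by $t^{\pm\mu}$ lie in $M_{b,a}$, by \eqref{support} with $|S|\le3$. Since the elements $t^p$ commute with one another, they all normalise $M_{b,a}$. Hence they normalise $M$, and
\begin{equation}\label{decomp}
\tN=M\cdot\{t^p:p\in P_B\}.
\end{equation}

\smallskip
\emph{Step 3: parallel hyperplanes give commuting subgroups.}
We first show:
\begin{equation}\label{vanish}
\text{if } p\in P_B \text{ vanishes on } \{y_b=a\}\subseteq\F_3^B,\text{ then } t^p \text{ centralises } M_{b,a}.
\end{equation}
Write $p=(b-a)\ell+p_0$, where $\ell\in\Lambda_B$ and $p_0$ does not involve $b$. Then $p_0$ vanishes on $\F_3^B$ and has degree at most $2$, so its coefficients are divisible by $3$. Thus $p$ is an integer combination of polynomials $p'$ of the forms $b-a$, $(b-a)b'$ and $3\mu$, where $b'\in B$ and $\mu$ is a monomial. Each such $p'$ vanishes on $\{y_b=a\}$. So $t^{p'}$ centralises $\Delta_{b,a}$, by a relation in at most three variables. It also commutes with the conjugating elements in the definition of $M_{b,a}$, and \eqref{vanish} follows.

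Now let $a\ne a'$ and $\ell\in\Lambda_B$. Choose $u\in\Lambda_{\{b\}}$ with value $0$ on $\{y_b=a\}$ and value $1$ on $\{y_b=a'\}$. Then $\ell=u\ell+(1-u)\ell$, and both summands lie in $P_B$. By \eqref{vanish}, $t^{u\ell}$ centralises $\Delta_{b,a}$ and $t^{(1-u)\ell}$ centralises $\Delta_{b,a'}$. Therefore
\[
\bigl[\Delta_{b,a}^{\,t^\ell},\Delta_{b,a'}\bigr]=[\Delta_{b,a},\Delta_{b,a'}]^{t^{(1-u)\ell}}=1,
\]
the last equality being a relation in $N_{\{b\}}$. Conjugating by the elements $t^{\ell'}$, $\ell'\in\Lambda_B$, we conclude that
\begin{equation}\label{commute}
[M_{b,a},M_{b,a'}]=1\quad(a\ne a'),\qquad M=M_{b,-1}M_{b,0}M_{b,1}.
\end{equation}

\smallskip
\emph{Step 4: a copy of $\Delta$ at each point.}
Fix $c\in B$ and put $B'=B\smallsetminus\{c\}$. Define
\[
e_{-1}=c-c^2,\qquad e_0=1+2c^2,\qquad e_1=-c-c^2,\qquad s_a=t^{e_a}.
\]
The polynomial $e_a$ has value $1$ on $\{y_c=a\}$ and $0$ elsewhere, and $s_{-1}s_0s_1=t$. By \eqref{vanish}, $s_a$ centralises $M_{c,a'}$ for $a'\ne a$, and $ts_a^{-1}$ centralises $M_{c,a}$.

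Let $y=(w,a)\in\F_3^{B'}\times\F_3=\F_3^B$. Write $\delta_w$ and $\Delta_w$ for $\delta_{\{w\}}$ and $\Delta_{\{w\}}$ in $N_{B'}$. Define subgroups of $\tN$ by
\[
K_w=\Delta_w\rtimes\langle t\rangle\le N_{B'},\qquad
J_y=\bigl\langle s_a^{\,\delta_w}:\delta\in\Delta\bigr\rangle,\qquad D_y=J_y' .
\]
Since $t$ commutes with $s_a$, the group $K_w$ normalises $J_y$.

We claim that $J_y\le M_{b,y_b}\langle s_a\rangle$ for every $b\in B$. For $b\ne c$ this holds because $\Delta_w\le M_{b,y_b}$, by \eqref{support}. For $b=c$, use \eqref{commute} to write $\delta_w=m'm$, where $m\in M_{c,a}$ and $m'$ lies in the product of the other two groups $M_{c,a'}$. Then $s_a^{\,\delta_w}=s_a^{\,m}$, which proves the claim. It follows that $ts_a^{-1}$ centralises $J_y$, and that
\begin{equation}\label{Dy}
D_y\le M_{b,y_b}\qquad\text{for all } b\in B.
\end{equation}

In $N_B$, conjugating $s_a$ by $\delta_w$ gives the same result as conjugating it by $\delta_{\{y\}}$. So $\pi(J_y)$ lies in $\Delta_{\{y\}}\rtimes\langle s_a\rangle\le N_B$. This group is isomorphic to $K_w$ via $\delta_{\{y\}}\mapsto\delta_w$, $s_a\mapsto t$. Composing with $\pi$ gives a homomorphism
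\[
\theta\colon J_y\to K_w,\qquad \theta(s_a^{\,\delta_w})=t^{\delta_w}.
\]
It is surjective, since its image contains $t$ and the elements $[t,\delta_w]$, and the latter generate $\Delta_w$ by (A2).

If $g=s_a^{\,\delta_w}$, then $\theta(g)g^{-1}=(ts_a^{-1})^{\delta_w}$ centralises $J_y$. So $g$ and $\theta(g)$ induce the same automorphism of $J_y$ by conjugation. This holds for a set of generators, hence for all $g\in J_y$. It has two consequences. First, $\ker\theta$ is central in $J_y$. Second, choosing $g$ with $\theta(g)=\delta_w$, we see that each generator $s_a^{\,\delta_w}$ is conjugate to $s_a$ within $J_y$. Thus $J_y^{\mathrm{ab}}$ is cyclic, and the surjection $J_y^{\mathrm{ab}}\to K_w^{\mathrm{ab}}=\Z$ is an isomorphism. By (A3) and Lemma~\ref{hom} we have $H_2(K_w)=0$, so \eqref{ganea} gives $\ker\theta=1$.

We conclude that $\pi$ maps $D_y$ isomorphically onto $\Delta_{\{y\}}$, and that
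\begin{equation}\label{coset}
s_a^{\,\delta_w}\in s_aD_{(w,a)}\qquad\text{for all }\delta\in\Delta.
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
Let $D$ be generated by the groups $D_y$, $y\in\F_3^B$. Distinct points differ in some coordinate, so these groups commute pairwise by \eqref{commute} and \eqref{Dy}. Hence $\pi$ maps $D$ isomorphically onto $\prod_y\Delta_{\{y\}}=C_B$.

The element $t$ normalises $D_y$. Each $t^{b-y_b}$ centralises $D_y$, by \eqref{vanish} and \eqref{Dy}. So all $t^\ell$ with $\ell\in\Lambda_B$ normalise $D$.

Let $w\in\F_3^{B'}$ and $\delta\in\Delta$. By \eqref{coset} there are $h_a\in D_{(w,a)}\le M_{c,a}$ with
\[
t^{\delta_w}=(s_{-1}h_{-1})(s_0h_0)(s_1h_1)=t\,h_{-1}h_0h_1 ;
\]
the second equality holds because $s_{a'}$ commutes with $h_a$ for $a'\ne a$. So $[t,\delta_w]\in D$, and (A2) gives $\Delta_w\le D$. Taking products over $w$ shows that $D$ contains the constant functions $\Delta$. Therefore $M\le D$.

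By \eqref{decomp}, every element of $\tN$ now has the form $ht^p$ with $h\in D$ and $p\in P_B$. Since $\pi$ maps $D$ isomorphically onto $C_B$ and $N_B=C_B\rtimes P_B$, the map $\pi$ is bijective.
\end{proof}

\section{A finite presentation}\label{s:fp}

Write $N[d]=N(V_d)\le N(R)$. By compactness, a locally constant function on $X(R)$ factors through some $X(V_d)$. So $N(R)$ is the directed union of the finitely presented groups $N[d]$, and $q\cdot N[d]=N[qd]$ for $q\in Q$.

\begin{lemma}\label{cube}
Let $|d|\ge5$. Then $N[d]$ is generated by the five subgroups $N[d-\eps_i]$. Suppose that $\rho_i\colon N[d-\eps_i]\to\Gamma$ are homomorphisms such that $\rho_i$ and $\rho_j$ agree on $N[d-\eps_i-\eps_j]$ whenever $i\ne j$. Then they have a common extension to $N[d]$.
\end{lemma}

\begin{proof}
The maps in \eqref{residue} combine to a homomorphism
\[
V_d\to\prod_{i=1}^5\Z[x]/(f_i)\cong\Z[x]/(f_1\cdots f_5),
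\]
where the isomorphism is given by the Chinese remainder theorem. This homomorphism is surjective, because $f_1\cdots f_5$ is monic of degree $40\le8|d|$. Let $B_0$ be a basis of its kernel, and for $1\le i\le 5$ let $B_i$ be a lift of a basis of the $i$th direct factor. Then $B=B_0\sqcup\dots\sqcup B_5$ is a basis of $V_d$, and $B\smallsetminus B_i$ is a basis of $V_{d-\eps_i}$. For $i\ne j$, the set $B\smallsetminus(B_i\cup B_j)$ is a basis of $V_{d-\eps_i}\cap V_{d-\eps_j}=V_{d-\eps_i-\eps_j}$.

A subset $S\subseteq B$ with $|S|\le4$ is disjoint from at least one of $B_1,\dots,B_5$, say $B_i$. Then $N_S\le N[d-\eps_i]$, so Proposition~\ref{local} gives the first assertion. Let $\rho_S$ be the restriction of $\rho_i$ to $N_S$. By hypothesis it does not depend on the choice of $i$. So the maps $\rho_S$ are compatible with inclusions, and they extend to $\rho\colon N[d]\to\Gamma$ by Proposition~\ref{local}. Finally $\rho$ extends $\rho_i$, because $N[d-\eps_i]$ is generated by the groups $N_S$ with $S\subseteq B\smallsetminus B_i$ and $|S|\le4$.
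\end{proof}

For $m\ge4$, call a family of homomorphisms $\rho_d\colon N[d]\to\Gamma$, indexed by all $d$ with $|d|=m$, \emph{coherent of level $m$} if for each $e$ with $|e|=m-1$ the five maps $\rho_{e+\eps_i}$ agree on $N[e]$.

\begin{lemma}\label{levels}
The groups $N[d]$ with $|d|=4$ generate $N(R)$. Every coherent family of level $4$ extends to a homomorphism $N(R)\to\Gamma$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{cube} by induction on $|d|$. For the second, take a coherent family of level $m\ge4$. For each $d$ with $|d|=m+1$, Lemma~\ref{cube} gives a homomorphism $\rho_d$ extending all five maps $\rho_{d-\eps_i}$. These form a coherent family of level $m+1$, since for $|e|=m$ each $\rho_{e+\eps_i}$ restricts to $\rho_e$. By induction we obtain $\rho_d$ for all $|d|\ge4$, with $\rho_{d+\eps_i}$ extending $\rho_d$. These maps define a homomorphism on the directed union $N(R)$.
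\end{proof}

\begin{proof}[Proof of Theorem~\ref{fp}]
Fix $d_0$ with $|d_0|=4$. For $1\le i\le4$, the element $q_i$ carries $N[d_0-\eps_i]$ onto $N[d_0-\eps_5]$, and both are subgroups of $N[d_0]$. Let $\Gamma$ be the quotient of the free product $N[d_0]*Q$ by the relations
\begin{equation}\label{rel}
q_i\,n\,q_i^{-1}=q_i\cdot n\qquad(1\le i\le4,\ n\in N[d_0-\eps_i]).
\end{equation}
It is enough to impose these for $n$ in finite generating sets, so $\Gamma$ is finitely presented. There is a natural homomorphism $\psi\colon\Gamma\to G(\Delta,\sigma)$. We construct its inverse.

Let $\rho_{d_0}\colon N[d_0]\to\Gamma$ be the natural map. Every $d$ with $|d|=4$ equals $qd_0$ for a unique $q\in Q$, and we put
\[
\rho_d(n)=q\,\rho_{d_0}(q^{-1}\cdot n)\,q^{-1}\qquad(n\in N[d]).
\]
Then
\begin{equation}\label{equiv}
\rho_{qd}(q\cdot n)=q\,\rho_d(n)\,q^{-1}\qquad(q\in Q,\ |d|=4,\ n\in N[d]).
\end{equation}
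Let $e=d_0-\eps_5$. Then $e+\eps_i=q_id_0$ for $i\le4$, and \eqref{rel} says that $\rho_{q_id_0}$ agrees with $\rho_{d_0}$ on $N[e]$. So the coherence condition holds at $e$. By \eqref{equiv} it holds on the whole $Q$-orbit of $e$, which consists of all $e'$ with $|e'|=3$.

By Lemma~\ref{levels}, the maps $\rho_d$ extend to $\rho\colon N(R)\to\Gamma$. The identity $\rho(q\cdot n)=q\rho(n)q^{-1}$ holds on generators by \eqref{equiv}, hence on all of $N(R)$. So $\rho$ and the natural map $Q\to\Gamma$ define a homomorphism $G(\Delta,\sigma)\to\Gamma$. Both groups are generated by $N[d_0]$ and $Q$, and on these generators this homomorphism is inverse to $\psi$.
\end{proof}

\section{Subgroups of finite index}

\begin{lemma}\label{periodic}
For each $r>8$ there is a set $O_r\subseteq X(R)$ of $3^r$ points that is fixed pointwise by a subgroup $Q_r\le Q$ of index less than $3^r$. The union of the sets $O_r$ is dense in $X(R)$.
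\end{lemma}

\begin{proof}
Choose $\xi$ with $\F_{3^r}=\F_3(\xi)$. Each $f_i$ is monic of degree less than $r$, so $f_i(\xi)\ne0$. Evaluation at $\xi$ therefore gives homomorphisms $R\to\F_{3^r}$ and $Q\to\F_{3^r}^\times$, with $(qv)(\xi)=q(\xi)v(\xi)$. Let $Q_r$ be the kernel of the second map, and let $O_r$ consist of the elements of $\Hom(R,\F_3)$ that factor through the first. Then $Q_r$ fixes $O_r$ pointwise.

The basis $x^j/f^d$, $0\le j<8|d|$, of $V_d$ is sent to the elements $\xi^j/f^d(\xi)$. These span $\F_{3^r}$ if $8|d|\ge r$, so $|O_r|=3^r$. They are linearly independent over $\F_3$ if $8|d|\le r$, and then $O_r$ maps onto $X(V_d)$. This gives density.
\end{proof}

\begin{proposition}\label{virtual}
Let $G=G(\Delta,\sigma)$. For each $r>8$, some subgroup of index less than $9^r$ in $G$ retracts onto a copy of $\Delta^r$. If $\Delta$ is residually finite, so is $G$.
\end{proposition}

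\begin{proof}
Let $\overline K=\Delta\rtimes\langle\tau\rangle$, where $\tau$ has order $3$ and $\delta^\tau=\sigma(\delta)$. For $y\in O_r$ the formula
\[
\mathrm{ev}_y(\phi\,t^p\,q)=\phi(y)\,\tau^{p(y)}
\]
defines a homomorphism $N(R)\rtimes Q_r\to\overline K$, because $Q_r$ fixes $y$. Choose distinct points $y_1,\dots,y_r\in O_r$. The maps $\mathrm{ev}_{y_j}$ combine to a homomorphism $N(R)\rtimes Q_r\to\overline K^{\,r}$. The preimage $G_r$ of $\Delta^r$ has index less than $3^r\cdot3^r$ in $G$. If $U_1,\dots,U_r$ are disjoint clopen neighbourhoods of $y_1,\dots,y_r$, then the subgroup $\Delta_{U_1}\times\dots\times\Delta_{U_r}$ of $G_r$ maps isomorphically onto $\Delta^r$. So it is a retract of $G_r$.

Suppose that $\Delta$ is residually finite. The quotient $G/C(R)=P(R)\rtimes Q$ is finitely generated and metabelian, hence residually finite by a theorem of Hall \cite{Hall}. It remains to consider an element $1\ne\phi\in C(R)$. By Lemma~\ref{periodic}, $\phi(y)\ne1$ for some $r$ and some $y\in O_r$. Thus $\mathrm{ev}_y(\phi)$ is a non-trivial element of the residually finite group $\overline K$. So $\phi$ lies outside some subgroup of finite index in $N(R)\rtimes Q_r$, and this subgroup has finite index in $G$.
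\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $(\Delta,\sigma)$ be the pair of Example~\ref{HW}, and put $G=G(\Delta,\sigma)$. This group is finitely presented by Theorem~\ref{fp} and residually finite by Proposition~\ref{virtual}. It has a normal series with factors $C(R)$, $P(R)$ and $Q$. The first is torsion-free and metabelian, and the other two are free abelian. So $G$ is torsion-free and soluble of derived length at most $4$.

The subgroup $\Z^{3r}$ has index $4^r$ in $\Delta^r$. Its preimage under the retraction of Proposition~\ref{virtual} has index less than $36^r$ in $G$ and retracts onto $\Z^{3r}$. The $j$th Betti number of this preimage is therefore at least $\binom{3r}{j}$.

It remains to see that the derived length is exactly $4$. In the notation of Lemma~\ref{periodic} we have $f_1(\xi)\ne f_2(\xi)$, because $f_1-f_2$ is non-zero modulo $3$ and has degree less than $r$. So $Q$ acts non-trivially on $X(R)$. Hence there is an element $v=qu-u$, with $q\in Q$ and $u\in R$, for which $U=\{y:y(v)=1\}$ is non-empty. We have $t^v\in G'$, and $\Delta_U=[\Delta_U,t^v]$ by (A2). This gives first $\Delta_U\le G'$ and then $\Delta_U\le G''$. So $G''$ is not abelian.
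\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
Ollivier and Wise \cite{OW} proved that for every finitely presented group $G$ there is an exact sequence $1\to L\to\Gamma\to G\to1$ in which $\Gamma$ is torsion-free and word-hyperbolic and $L$ has Kazhdan's property (T). Apply this to the group of Theorem~\ref{A}. Then $\vb_1(\Gamma)\ge\vb_1(G)=\infty$.

Suppose that a subgroup $\Gamma_0$ of finite index in $\Gamma$ maps onto a free group $F$. The group $L\cap\Gamma_0$ has property (T), so its image in $F$ is a free group with property (T) and is therefore trivial. Thus $F$ is a quotient of a subgroup of $G$, and so is soluble. Hence $\Gamma$ is not large.
\end{proof}

\section{Arbitrary virtual quotients}\label{s:general}

To prove Theorem~\ref{C} we need more admissible pairs. We first arrange (A1) and (A2), and then (A3).

\begin{lemma}\label{A12}
Let $H$ be a finitely presented group. There is a pair $(\Delta,\sigma)$ satisfying \textup{(A1)} and \textup{(A2)} with $\Delta=W\rtimes(\Z/2)^2$, where $W$ is a subgroup of $H^4$ that maps onto $H$.
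\end{lemma}

\begin{proof}
Let $W=\{(h_1,\dots,h_4)\in H^4:h_1h_2h_3h_4\in H'\}$. A subgroup of a finite direct product of finitely presented groups is finitely presented if its projection to each pair of factors has finite index \cite[Theorem~A]{BHMS}. The group $W$ maps onto each pair of factors, so it is finitely presented.

For $i\ne j$ and $h\in H$, let $u_{ij}(h)\in W$ have entry $h$ in position $i$, entry $h^{-1}$ in position $j$, and $1$ elsewhere. If $i,j,k$ are distinct, then $[u_{ij}(g),u_{ik}(h)]$ has entry $[g,h]$ in position $i$ and $1$ elsewhere. So the subgroup generated by the elements $u_{ij}(h)$ contains $(H')^4$. These elements also generate $W/(H')^4$, so they generate $W$.

The alternating group $A_4$ acts on $W$ by permuting coordinates. Let $\Delta\le W\rtimes A_4$ be the preimage of the Klein four-group, and let $\sigma$ be conjugation by a $3$-cycle. Then (A1) holds. The subgroup $[\Delta,\sigma]$ contains the Klein four-group, so $A_4$ acts trivially on $\Delta/[\Delta,\sigma]$. Since $A_4$ is $2$-transitive, the image of $u_{ij}(h)$ in this quotient does not depend on $(i,j)$. The relation $u_{12}(h)u_{23}(h)=u_{13}(h)$ shows that this image is trivial. This proves (A2).
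\end{proof}

\begin{lemma}\label{cover}
If $(\Delta,\sigma)$ satisfies \textup{(A1)} and \textup{(A2)}, then there are an admissible pair $(\widehat\Delta,\widehat\sigma)$ and an epimorphism $\widehat\Delta\to\Delta$ with polycyclic kernel.
\end{lemma}

\begin{proof}
We take two successive central extensions. We use repeatedly that if $E\to\Gamma$ is a central extension, then every subgroup of $E$ that maps onto $\Gamma$ has derived subgroup $E'$.

\smallskip
\emph{Step 1: making $H_2$ finite of order prime to $3$.}
Let $m=|\Delta^{\mathrm{ab}}|$, which is prime to $3$ by Lemma~\ref{hom}. Put $A=H_2(\Delta)\otimes\Z[1/m]$, and let $\iota\colon H_2(\Delta)\to A$ be the natural map. Every element of its kernel or cokernel is killed by a power of $m$. The kernel is finite, since $H_2(\Delta)$ is finitely generated.

We have $\Hom(\Delta^{\mathrm{ab}},A)=\Ext(\Delta^{\mathrm{ab}},A)=0$, so $H^2(\Delta,A)=\Hom(H_2(\Delta),A)$. Let $E$ be the central extension of $\Delta$ by $A$ with class $\iota$. As $\iota$ is $\sigma$-equivariant, $\sigma$ lifts to an automorphism of $E$ that acts naturally on $A$. We denote the lift by $\sigma$ too. Its cube acts trivially on $A$ and on $\Delta$, so it differs from the identity by an element of $\Hom(\Delta,A)=0$. Thus $\sigma^3=1$ on $E$. By \eqref{ganea}, every element of $E^{\mathrm{ab}}$ is killed by a power of $m$.

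Choose a finitely generated $\sigma$-invariant subgroup $E_1\le E$ that maps onto $\Delta$, and put $\Delta_1=[E_1,\sigma]$. The groups $E_1$, $\Delta_1$ and $[\Delta_1,\sigma]$ all map onto $\Delta$, so each has derived subgroup $E'$. The abelian group $E_1/E'$ is finite of order prime to $3$, so $\sigma-1$ and $(\sigma-1)^2$ have the same image on it. Hence $[\Delta_1,\sigma]=\Delta_1$. Also $\Delta_1$ has finite index in $E_1$, so it is finitely generated. Since $\Delta$ is finitely presented, the central kernel $Z_1=\Delta_1\cap A$ of $\Delta_1\to\Delta$ is finitely generated, and $\Delta_1$ is finitely presented. So $(\Delta_1,\sigma)$ satisfies (A1) and (A2).

By naturality of \eqref{ganea}, the map $H_2(\Delta)\to Z_1\le A$ associated with $\Delta_1$ is $\iota$. We get an exact sequence
\[
Z_1\otimes\Delta_1^{\mathrm{ab}}\to H_2(\Delta_1)\to\ker\iota\to0 .
\]
It shows that $H_2(\Delta_1)$ is finite of order prime to $3$.

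\smallskip
\emph{Step 2: killing the coinvariants.}
Let $K_1=\Delta_1\rtimes_\sigma\Z/3$. By Lemma~\ref{hom}, $K_1^{\mathrm{ab}}=\Z/3$ and $Z_2=H_2(K_1)$ is finite of order prime to $3$. Let $K_2$ be a central extension of $K_1$ by $Z_2$ whose class maps to the identity in $\Hom(H_2(K_1),Z_2)$. By \eqref{ganea}, $K_2^{\mathrm{ab}}=\Z/3$, and $H_2(K_2)$ is a quotient of $Z_2\otimes\Z/3=0$.

Let $\widehat\Delta=K_2'$. This is the preimage of $\Delta_1$, so it is finitely presented. Since $|Z_2|$ is prime to $3$, the generator of $\Z/3\le K_1$ lifts to an element of order $3$ in $K_2$. Let $\widehat\sigma$ be conjugation by this element, so that $K_2=\widehat\Delta\rtimes_{\widehat\sigma}\Z/3$. The subgroup $[\widehat\Delta,\widehat\sigma]$ maps onto $\Delta_1$, so it contains $\widehat\Delta'$. Hence
\[
\widehat\Delta=K_2'=\widehat\Delta'\,[\widehat\Delta,\widehat\sigma]=[\widehat\Delta,\widehat\sigma].
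\]
Lemma~\ref{hom} now gives $H_2(\widehat\Delta)_{\widehat\sigma}\cong H_2(K_2)=0$, so the pair is admissible. The kernel of $\widehat\Delta\to\Delta$ has a normal series with factors $Z_2$ and $Z_1$, so it is polycyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Apply Lemma~\ref{A12} to $H$, apply Lemma~\ref{cover} to the resulting pair, and put $G=G(\widehat\Delta,\widehat\sigma)$. This group is finitely presented by Theorem~\ref{fp}. A subgroup of index $4$ in $\widehat\Delta$ maps onto $H$. So Proposition~\ref{virtual} gives, for every $n$, a subgroup of finite index in $G$ that maps onto $H^n$.

Solubility, amenability and the absence of non-abelian free subgroups are each preserved by taking subgroups and extensions. So each passes from $H$ to $\widehat\Delta$. The group $C(R)$ is a directed union of finite powers of $\widehat\Delta$, and has the same derived length as $\widehat\Delta$ in the soluble case. So each property passes to $C(R)$, and then to $G$, since $G/C(R)$ is metabelian. Finally, if $H$ is polycyclic, then $\widehat\Delta$ is polycyclic and hence residually finite. In that case $G$ is residually finite by Proposition~\ref{virtual}.
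\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $H$ be a finite soluble group of Fitting length $k$, and let $G$ be given by Theorem~\ref{C}. Suppose that $G$ has a subgroup of finite index $m$ with Fitting length less than $k$. Then, for every $n$, the group $H^n$ has a subgroup of index at most $m$ with Fitting length less than $k$. This subgroup projects to a proper subgroup of each factor $H$, so its index is at least $2^n$. This is impossible for large $n$.
\end{proof}

\end{document}
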